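\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,dsfont,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\one}{\mathds 1}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\allowdisplaybreaks

\title[Beyond square-root cancellation]{Beyond square-root cancellation in the theorems of Khintchine and Duffin--Schaeffer}
\author{Claude}
\date{Autonomous unpublished manuscript}

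\begin{document}
\begin{abstract}
Schmidt's quantitative form of Khintchine's theorem counts the approximations with denominator at most $N$ to a typical real number, with main term $\Phi(N)$ and error $O(\Phi(N)^{1/2+\eps})$. We prove that the error is $O(\Phi(N)^{1/4}(\log N)^{O(1)})$, for every non-increasing approximation function and for systems of linear forms of every size, and that the exponent $1/4$ is optimal. We also treat the reduced fractions counted in the Duffin--Schaeffer problem. When the approximation function is non-increasing and the main term $\Psi(N)$ grows polynomially, we show that the mean absolute error has exponent exactly $\Theta/2$, where $\Theta$ is the supremum of the real parts of the zeros of $\zeta$. For these functions the error is almost surely $o(\Psi(N)^{1/2})$, and it is $O(\Psi(N)^{1/3+\eps})$ if $\Theta=1/2$.
\end{abstract}
\maketitle
\tableofcontents

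\section{Introduction}

Given $\psi:\N\to[0,1/2]$ and a typical real number $\alpha$, how accurately can one predict the number of integer solutions $(a,n)$ of
\begin{equation}\label{eq:basic}
|n\alpha-a|\le\psi(n),\qquad 1\le n\le N\,?
\end{equation}
Let $R(N,\alpha)$ count all solutions, and let $S(N,\alpha)$ count those with $\gcd(a,n)=1$. Their averages over $\alpha\in[0,1]$ are
\[
\Phi(N):=\sum_{n\le N}2\psi(n)\qquad\text{and}\qquad\Psi(N):=\sum_{n\le N}\frac{2\varphi(n)\psi(n)}{n}.
\]
The classical answer for $R$ dates from 1960.

\begin{Theorem}[Schmidt \cite{S60}; see {\cite[Theorem 4.1]{H98}}]\label{T:Schmidt}
If $\psi$ is non-increasing and $\Phi(N)\to\infty$, then for almost all $\alpha$ and every $\eps>0$,
\[
R(N,\alpha)=\Phi(N)+O\big(\Phi(N)^{1/2}(\log\Phi(N))^{2+\eps}\big).
\]
\end{Theorem}

For $S$ no monotonicity is needed. Koukoulopoulos and Maynard \cite{KM} proved the Duffin--Schaeffer conjecture, and Aistleitner, Borda and Hauke \cite{ABH} obtained an asymptotic formula. Hauke-Treuer, Vazquez and Walker \cite{HVW} simplified both proofs and sharpened the error term. The following stronger bound was found independently.

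\begin{Theorem}[Koukoulopoulos--Maynard--Yang \cite{KMY}]\label{T:KMY}
If $\Psi(N)\to\infty$, then for almost all $\alpha$ and every $\eps>0$,
\[
S(N,\alpha)=\Psi(N)+O\big(\Psi(N)^{1/2+\eps}\big).
\]
\end{Theorem}

The exponent $1/2$ also appears in higher dimensions \cite{OR,S60,S64}, and there are two reasons to regard it as final. First, as observed in \cite{HVW}, the proofs in this subject all estimate a second moment, whose diagonal terms rule out a smaller exponent. Second, the central limit theorems of LeVeque \cite{L60} and Fuchs \cite{F03} show that $1/2$ is attained for certain $\psi$.

Those limit theorems, however, concern functions with $\Phi(N)\ll\log N$. We show that once the main term is appreciably larger, the correct exponent in Schmidt's theorem is $1/4$. This holds for any system of $k$ linear forms in $l$ variables. Write $|\cdot|$ for the supremum norm on $\Z^l$, and $\|\cdot\|$ for the distance to $\Z^k$ in the supremum norm. For $\alpha\in[0,1]^{k\times l}$ and a fixed $\gamma\in\R^k$, we extend our notation by setting
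\[
R(N,\alpha):=\#\{n\in\Z^l:1\le|n|\le N,\ \|\alpha n-\gamma\|\le\psi(|n|)\},\qquad
\Phi(N):=\sum_{1\le|n|\le N}(2\psi(|n|))^k.
\]
(When $k=l=1$ and $\gamma=0$ this doubles the previous quantities, which is immaterial.)

\begin{Theorem}[Fourth-root cancellation]\label{T:fourth}
Fix $k,l\ge1$ and $\gamma\in\R^k$.
\begin{enumerate}
\item For every non-increasing $\psi:\N\to[0,1/2]$ and almost every $\alpha$,
\[
R(N,\alpha)=\Phi(N)+O\big(\Phi(N)^{1/4}(\log N)^{k+l+3}\big)\qquad(N\ge2).
\]
\item For every $\sigma\in(0,1)$ there is a non-increasing $\psi$ with $\Phi(N)\asymp N^\sigma$ such that
\begin{equation}\label{eq:omega}
\limsup_{N\to\infty}\frac{|R(N,\alpha)-\Phi(N)|}{\Phi(N)^{1/4}}>0\qquad\text{for almost every }\alpha.
\end{equation}
\item If $k=l=1$ and $\gamma=0$, then \eqref{eq:omega} holds for $\psi(n)=\frac12n^{-s}$, for every $s\in(0,1)$.
\end{enumerate}
\end{Theorem}

For reduced fractions the zeros of the Riemann zeta function intervene. Put
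\[
E(N,\alpha):=S(N,\alpha)-\Psi(N),\qquad \Theta:=\sup\{\Re\rho:\zeta(\rho)=0\}\in[1/2,1].
\]

\begin{Theorem}[Reduced fractions]\label{T:reduced}
Let $\psi:\N\to[0,1/2]$ be non-increasing, and suppose that $\Psi(N)\ge N^\delta$ for some $\delta>0$ and all large $N$.
\begin{enumerate}
\item We have
\[
\limsup_{N\to\infty}\frac{\log\int_0^1|E(N,\alpha)|\dd\alpha}{\log\Psi(N)}=\frac\Theta2.
\]
\item For almost every $\alpha$ and every $\eps>0$,
\[
\frac1N\sum_{M\le N}|E(M,\alpha)|\ll\Psi(N)^{\frac\Theta2+\eps}\qquad\text{and}\qquad E(N,\alpha)\ll\Psi(N)^{\frac1{4-2\Theta}+\eps}.
\]
\item There is an absolute constant $c>0$ such that, for almost every $\alpha$ and all large $N$,
\[
E(N,\alpha)\ll\Psi(N)^{1/2}\exp\big(-c\sqrt{\log\Psi(N)}\big).
\]
\end{enumerate}
\end{Theorem}

\begin{Corollary}
Fix any one function $\psi$ as in Theorem \ref{T:reduced}. The Riemann hypothesis is equivalent to the assertion that $\int_0^1|S(N,\alpha)-\Psi(N)|\dd\alpha\ll_\eps\Psi(N)^{1/4+\eps}$ for every $\eps>0$.
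\end{Corollary}

A recent preprint \cite{OAI} asserts that $\Theta\le7/8$, which gives the exponents $7/16$ and $4/9$ in part (2). An announcement by Alp\"oge of a proof that $\Theta=1/2$ is reported in \cite[Section 6.2]{Guo}, and this gives $1/4$ and $1/3$. We have not checked these works, and none of our proofs depends on them.

The power savings in Theorem \ref{T:reduced} come from an estimate valid for arbitrary $\psi$. It involves the following measure of oscillation.

\begin{Definition}[Weighted variation]
For $\psi:\N\to[0,1/2]$ we set
\[
V(N):=1+N\psi(N)+\sum_{n<N}n\,|\psi(n+1)-\psi(n)|.
\]
\end{Definition}
\noindent The function $V$ is non-decreasing, so $n\psi(n)\le V(N)$ for all $n\le N$.

\begin{Theorem}[Main technical result]\label{T:main}
Let $\psi:\N\to[0,1/2]$ be arbitrary and let $\eps>0$. Then
\begin{equation}\label{eq:mainL1}
\int_0^1|E(N,\alpha)|\dd\alpha\ll_\eps N^\eps\,V(N)^{\Theta/2},
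\end{equation}
and for almost every $\alpha$,
\begin{equation}\label{eq:mainae}
E(N,\alpha)\ll N^\eps\,V(2N)^{\frac1{4-2\Theta}}.
\end{equation}
\end{Theorem}

\subsection*{Remarks}
\begin{enumerate}
\item Theorem \ref{T:fourth} improves on Theorem \ref{T:Schmidt} as soon as $\Phi(N)\ge(\log N)^{20}$. The limit theorems quoted above show that some power of $\log N$ must be present.
\item The exponent $1/2$ in Theorem \ref{T:KMY} cannot be lowered for all $\psi$, as shown in \cite{KMY}. When $\Psi$ grows polynomially, \eqref{eq:mainL1} beats square-root cancellation whenever $V(N)\le\Psi(N)^{\kappa}$ with $\kappa<1/\Theta$ fixed.
\item We do not determine the best exponent in the second estimate of Theorem \ref{T:reduced}(2). The loss against $\Theta/2$ comes only from Lemma \ref{L:rect}, which needs cancellation in a twisted M\"obius sum uniformly in $N$. A similar obstacle occurs in counting squarefree integers \cite{MV}.
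\end{enumerate}

\subsection*{Theorem \ref{T:main} implies the power savings in Theorem \ref{T:reduced}}
If $\psi$ is non-increasing, then partial summation gives $V(N)=1+\sum_{n\le N}\psi(n)\asymp1+\Psi(N)$, and so $V(2N)\le2V(N)$. Since $N\le\Psi(N)^{1/\delta}$, the upper bound in part (1) and the second estimate in part (2) follow at once. By \eqref{eq:mainL1} and Markov's inequality, the set of $\alpha$ with
\[
2^{-j}\sum_{M\le2^j}|E(M,\alpha)|>\Psi(2^j)^{\Theta/2+\eps}
\]
has measure $O(2^{-j\delta\eps/2})$. The Borel--Cantelli lemma now gives the first estimate in part (2) for powers of two, and hence for all $N$. \qed

\medskip
Section \ref{S:strategy} states two propositions about a single dyadic range of denominators. Section \ref{S:BV} collects lemmas on functions of bounded variation, and Sections \ref{S:block} and \ref{S:mobius} prove the propositions. The remaining upper bounds are deduced in Section \ref{S:app}. Section \ref{S:lower} contains the three lower bounds.

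\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$ and $\widehat G(\xi)=\int G(x)e(-\xi\cdot x)\dd x$. The M\"obius and divisor functions are $\mu$ and $\tau$. The letter $\HH$ denotes a finite-dimensional Hilbert space with norm $|\cdot|$, and no constant depends on its dimension. For a finitely supported $c:\Z\to\HH$ we put $\TV(c)=\sum_n|c(n+1)-c(n)|$, so that $\sup|c|\le\TV(c)$. A sequence given on an interval is extended by zero. Implied constants may depend on $k$, $l$ and $\eps$. In almost-everywhere statements, and in Theorem \ref{T:reduced} and its proof, they may also depend on $\alpha$, $\gamma$ and $\psi$.

We use the standard estimates
\begin{equation}\label{eq:zeta}
\frac1{\zeta(\sigma+it)}\ll(1+|t|)^\eps\quad(\sigma\ge\Theta+\eps),\qquad
\sum_{d\le x}\mu(d)d^{it}\ll x^{\Theta+\eps}(1+|t|)^\eps.
\end{equation}
Both are trivial if $\Theta=1$. Otherwise the first is Littlewood's bound, and the second follows from it by Perron's formula. See \cite[Sections 14.2 and 14.25]{T}, where the proofs are written for $\Theta=1/2$ and apply equally to any $\Theta<1$.

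\section{Proof strategy}\label{S:strategy}

The variance can greatly overstate the typical error. For example, if $\psi\equiv1/2$ then $S(N,\alpha)=1$ for $0<\alpha<1/(2N)$. This short interval contributes $\gg N$ to the variance, but only $O(1)$ to the mean absolute error. We therefore estimate first moments.

\begin{Proposition}[All solutions in a dyadic range]\label{P:block}
Let $X\ge1/2$ and $0\le y\le1/2$, and put $A=X^ly^k$. Let $\psi$ be non-increasing on the integers in $(X,2X]$, with values in $[0,y]$. Then
\[
\int_{[0,1]^{k\times l}}\max_{N\le2X}\Big|\sum_{X<|n|\le N}\big(\one_{[\|\alpha n-\gamma\|\le\psi(|n|)]}-(2\psi(|n|))^k\big)\Big|\dd\alpha
\ll\min\big(A,\ A^{1/4}(\log(X+2))^{k+l+1}\big).
\]
\end{Proposition}

We expand the indicator functions in Fourier series and cut at frequency $T/y$. Up to logarithms, the frequencies above the cut have $L^2$ norm $(A/T)^{1/2}$, by a divisor argument of the kind used for Theorem \ref{T:Schmidt}. The frequencies below the cut carry most of the variance. Their coefficients have small variation in $n$, however, and their $L^1$ norm is only $T^{1/2}$. The two bounds balance at $T=A^{1/2}$.

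For reduced fractions we need more general weights. Let $f:\Z\times\R\to\HH$ be bounded and measurable, with bounded support contained in $\N\times\R$. Define
\begin{align*}
\Delta f(\alpha)&:=\sum_{n\ge1}\Big(\sum_{a\in\Z}f(n,n\alpha-a)-\int_\R f(n,\eta)\dd\eta\Big),\\
\Delta^*f(\alpha)&:=\sum_{n\ge1}\Big(\sum_{\gcd(a,n)=1}f(n,n\alpha-a)-\frac{\varphi(n)}n\int_\R f(n,\eta)\dd\eta\Big).
\end{align*}
We apply $\Delta$ and $\Delta^*$ to functions on $\R^2$ by restriction. M\"obius inversion and the triangle inequality give
\begin{equation}\label{eq:inversion}
\Delta^*f=\sum_{d\ge1}\mu(d)\,\Delta\big(f(d\,\cdot\,,d\,\cdot\,)\big),\qquad
\int_0^1|\Delta^*f|\dd\alpha\le2\sum_n\int|f(n,\eta)|\dd\eta.
\end{equation}

\begin{Proposition}[Reduced solutions in a dyadic range]\label{P:mobius}
Let $X\ge2$ and $1/X\le y\le X$. Let $f:\Z\times\R\to\HH$ be supported in $(X,2X]\times[-\frac12,\frac12]$, with $|f|\le1$. Suppose that, for all real $z$,
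\begin{equation}\label{eq:hyp}
\sum_n\int|f(n+1,\eta)-f(n,\eta)|\dd\eta\ll y,\qquad
\sum_n\int|f(n,\eta+z)-f(n,\eta)|\dd\eta\ll X|z|.
\end{equation}
Then $\int_0^1|\Delta^*f|\dd\alpha\ll X^\eps(Xy)^{\Theta/2}$.
\end{Proposition}

Inserting Proposition \ref{P:block} into \eqref{eq:inversion} term by term gives only $A^{1/2}$, so we must find cancellation in the sum over $d$. Both frequency ranges can be controlled by $L^2$ Sobolev norms of the weight. In these norms the sum over $d$ acts as a Mellin multiplier, to which \eqref{eq:zeta} applies. We allow vector values in order to control the maximum over $N$.

\subsection*{Remarks}
\begin{enumerate}
\item The exponent $1/4$ is familiar from Kendall's work \cite{Ke} on lattice points in a randomly translated oval. There it comes from a second moment over translations, an average that is not available here.
\item For a fixed target, Kesten \cite{Kes} and Dolgopyat--Fayad \cite{DF} found the typical discrepancy of a toral translation by isolating the resonant frequencies.
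\item The use of $1/\zeta$ to handle large $d$ goes back to work on squarefree integers \cite{MV} and primitive lattice points \cite{HN}. Our lower bound for reduced fractions is modelled on Zagier's observation \cite{Za} that averages over closed horocycles detect the zeros of $\zeta$.
\end{enumerate}

\section{Bounded variation lemmas}\label{S:BV}

The first lemma is the dyadic estimate behind the theorems of Bernstein and Zygmund on absolutely convergent Fourier series \cite[Chapter VI]{Zy}.

\begin{Lemma}\label{L:bern}
Let $G:\R\to\HH$ have compact support, supremum at most $b$ and total variation at most $v$. Then $\int_{T\le|\xi|\le2T}|\widehat G(\xi)|\dd\xi\ll(bv)^{1/2}$ for every $T>0$.
\end{Lemma}
\begin{proof}
Put $z=1/(4T)$. Then $\int|G(x+z)-G(x)|^2\dd x\le2bvz$, and $|e(\xi z)-1|^2\ge2$ on the range of integration. By Plancherel's theorem, $|\widehat G|^2$ has integral at most $bvz$ over that range. Now apply Cauchy--Schwarz.
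\end{proof}

For $j\ge0$, cut the integers in $(X,2X]$ into consecutive blocks of length $2^j$, starting from the left and allowing the last block to be shorter. Call this partition $\II_j$, and write $n_I$ for the first element of a block $I$. Every initial segment of $(X,2X]\cap\Z$ is a disjoint union of blocks, with at most one from each of $O(\log X)$ partitions $\II_j$. This is the Rademacher--Menshov decomposition.

\begin{Lemma}[Maximal exponential sums]\label{L:max}
Let $X\ge2$, and let $c:\Z\to\mathbb C$ be supported in $(X,2X]$, with $|c|\le b$ and $\TV(c)\le v$. Then
\[
\int_0^1\max_N\Big|\sum_{n\le N}c(n)e(n\beta)\Big|\dd\beta\ll(bv)^{1/2}(\log X)^2.
\]
\end{Lemma}
\begin{proof}
We may assume $b\le v$. Fix $j$, and define the vector-valued sequence
\[
\mathbf c(n):=\big((c(n)-c(n_I))\one_{[n\in I]}\big)_{I\in\II_j}.
\]
Then $|\mathbf c|\le2b$, $\TV(\mathbf c)\le2v$, and
\[
\max_{I\in\II_j}\Big|\sum_{n\in I}c(n)e(n\beta)\Big|\ll b\min(X,\|\beta\|^{-1})+\Big|\sum_n\mathbf c(n)e(n\beta)\Big|.
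\]
The first term has integral $O(b\log X)$. For $|\beta|\le1/2$ the second is comparable to $|\widehat G(-\beta)|$, where $G(x)=\mathbf c(\lfloor x\rfloor)$. The range $|\beta|\le1/X$ contributes $O(b)$, and the rest contributes $O((bv)^{1/2}\log X)$ by Lemma \ref{L:bern}. Summing over $j$ proves the lemma.
\end{proof}

\begin{Lemma}[M\"obius sums]\label{L:mob}
Let $D\ge1$, and let $g:\Z\to\mathbb C$ be supported in $[D,2D)$, with $|g|\le b$ and $\TV(g)\le v$. Then
\[
\sum_d\mu(d)g(d)\ll D^{\Theta+\eps}(bv)^{1/2}.
\]
\end{Lemma}
\begin{proof}
We may assume that $b\le v$, $D\ge2$ and $\eps<1/4$. Let $G$ be the piecewise linear function with $G(\log d)=g(d)$ for $d\in\N$ and $G=0$ on $(-\infty,0]$. Its support has length $O(1)$, and $\int|G'|^2\ll bDv$. We claim that
\[
\int|\widehat G(\xi)|(1+|\xi|)^\eps\dd\xi\ll D^{\eps}(bv)^{1/2}.
\]
This is trivial on $|\xi|\le1$, and follows from Lemma \ref{L:bern} on $1<|\xi|\le D$. On $|\xi|>D$ it follows from Cauchy--Schwarz and the bound for $\int|G'|^2$. By Fourier inversion our sum equals $\int\widehat G(\xi)\sum_{D\le d<2D}\mu(d)d^{2\pi i\xi}\dd\xi$. Apply \eqref{eq:zeta} and rescale $\eps$.
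\end{proof}

\section{Proof of Proposition \ref{P:block}}\label{S:block}

For $n\ne0$, the point $\alpha n$ is uniformly distributed modulo $\Z^k$. The triangle inequality therefore gives the bound $O(A)$, and we may assume that $A\ge1$ and $X\ge2$. Put $L=\log X$ and $H=A^{1/2}/y$. Then $2\le H\le X^{O(1)}$.

The summand indexed by $n$ has the $L^2$ expansion
\[
\sum_{h\in\Z^k\setminus\{0\}}c_h(|n|)\,e(-h\cdot\gamma)\,e(h\cdot\alpha n),\qquad
c_h(m):=\prod_{i=1}^k\frac{\sin(2\pi h_i\psi(m))}{\pi h_i},
\]
where a factor with $h_i=0$ means $2\psi(m)$. The $i$th factor is bounded by $\min(2y,1/|h_i|)$. It is a $2$-Lipschitz function of $\psi(m)$, so its variation in $m$ is $O(y)$. Hence, on $(X,2X]$,
\begin{equation}\label{eq:coeff}
|c_h|\le r(h):=\prod_{i=1}^k\min\Big(2y,\frac1{|h_i|}\Big),\qquad \TV(c_h)\ll r(h)(1+y|h|),
\end{equation}
where $|h|=\max_i|h_i|$.

\medskip
\textbf{Low frequencies}. Fix $h$ with $0<|h|\le H$. Then $h\cdot\alpha n=n\cdot\beta$, where $\beta=\alpha^{\mathsf T}h$ is uniformly distributed modulo $\Z^l$. Write $K_m(t)=\sum_{|u|\le m}e(ut)$ for the Dirichlet kernel. Sorting $n$ by the first coordinate of absolute value $m$ gives
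\[
\sum_{|n|=m}e(n\cdot\beta)=\sum_{i=1}^l\sum_\pm e(\pm m\beta_i)\prod_{j<i}K_{m-1}(\beta_j)\prod_{j>i}K_m(\beta_j).
\]
If $\|t\|\ge1/X$, then $K_m(t)$ is a linear combination of $e(mt)$ and $e(-mt)$, with coefficients $O(\|t\|^{-1})$ independent of $m$. If $\|t\|<1/X$, we use instead that $K_m(t)$ has variation $O(X)$ for $m\le2X$.

Fix $i$ and the coordinates $\beta_j$ with $j\ne i$. The product of kernels is then a sum of $O(1)$ sequences $u(m)e(m\theta)$ on $(X,2X]$, each independent of $\beta_i$, with
\[
\TV(u)\ll U:=\prod_{j\ne i}\min(X,\|\beta_j\|^{-1}).
\]
By \eqref{eq:coeff}, we may apply Lemma \ref{L:max} in the variable $\beta_i$ to the sequence $c_hu$, with $b\ll r(h)U$ and $v\ll r(h)UA^{1/2}$. The integral of $U$ over the other coordinates is $O(L^{l-1})$. The frequency $h$ therefore contributes $O(r(h)A^{1/4}L^{l+1})$ to the integral of the maximum. Since $\sum_{|h|\le H}r(h)\ll L^k$, the low frequencies contribute $O(A^{1/4}L^{k+l+1})$ in total.

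\medskip
\textbf{High frequencies}. For a block $I$, let $W_I(\alpha)$ be the sum of the terms with $|n|\in I$ and $|h|>H$. The character $e(h\cdot\alpha n)$ corresponds to the rank one integer matrix $hn^{\mathsf T}$. This matrix has exactly $2\tau(\gcd(h)\gcd(n))$ representations of that form, and this number is at most $2\tau(|h|)\tau(|n|)$. Parseval's identity and Cauchy--Schwarz give, for every $j$,
\[
\sum_{I\in\II_j}\int|W_I|^2\dd\alpha\ll\sum_{X<|n|\le2X}\tau(|n|)\sum_{|h|>H}\tau(|h|)r(h)^2
\ll X^lL\cdot y^{k-1}\sum_{m>H}\frac{\tau(m)}{m^2}\ll A^{1/2}L^2.
\]
Here we summed over all but a largest coordinate of $h$, using $\sum_{u\in\Z}\min(2y,1/|u|)^2\ll y$. The maximum over $N$ of the high-frequency part is at most $\sum_j(\sum_{I\in\II_j}|W_I|^2)^{1/2}$, which has integral $O(A^{1/4}L^2)$. This completes the proof. \qed

\section{Proof of Proposition \ref{P:mobius}}\label{S:mobius}

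We begin with a pair of estimates for smooth weights. In this section $\|\cdot\|_2$ is the norm of $L^2(\R^2;\HH)$.

\begin{Lemma}[Smooth weights]\label{L:smooth}
Let $G:\R^2\to\HH$ be smooth, with compact support in $(0,3X]\times[-1,1]$. Let $B,P>0$ and $K\ge1$ satisfy $\|\partial_x^i\partial_\eta^jG\|_2\le BP^iK^j$ for $i,j\in\{0,1\}$. Then
\[
\int_0^1|\Delta G|\dd\alpha\ll B\min\big((PK)^{1/2},\ (XK)^\eps(1+P)^{1/2}\big).
\]
\end{Lemma}
\begin{proof}
Put $c(x,h)=\int G(x,\eta)e(-h\eta)\dd\eta$. Poisson summation in $a$ gives
\[
\Delta G(\alpha)=\sum_{h\ne0}\sum_{m\ge1}c(m,h)e(mh\alpha).
\]
A function $g$ supported in $[-1,1]$ satisfies $\sum_{h\in\Z}|\widehat g(h)|^2\le2\int|g|^2$. We apply this in $\eta$, and Plancherel's theorem in $x$, to each of the four functions $\partial_x^i\partial_\eta^jG$. This gives
\[
W:=\sum_{h\ne0}\int_\R\Big(1+\frac{\xi^2}{P^2}\Big)\Big(1+\frac{h^2}{K^2}\Big)|\widehat G(\xi,h)|^2\dd\xi\ll B^2.
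\]

For the first bound, Poisson summation in $m$ gives $\sum_mc(m,h)e(m\beta)=\sum_{u\in\Z}\widehat G(u-\beta,h)$. Since $\beta=h\alpha$ is uniformly distributed modulo $1$, Cauchy--Schwarz yields
\[
\int_0^1|\Delta G|\dd\alpha\le\sum_{h\ne0}\int_\R|\widehat G(\xi,h)|\dd\xi\ll(PKW)^{1/2}.
\]

For the second bound, Parseval's identity and the divisor bound give
\[
\int_0^1|\Delta G|^2\dd\alpha\le\sum_{h\ne0}\sum_{m\ge1}\tau(m|h|)|c(m,h)|^2\ll(XK)^\eps\sum_{h\ne0}\Big(1+\frac{h^2}{K^2}\Big)\sum_m|c(m,h)|^2.
\]
By the Sobolev--Gallagher inequality, the inner sum is at most
\[
\int\big(|c|^2+2|c||\partial_xc|\big)\dd x\le(1+P)\int\big(|c|^2+P^{-2}|\partial_xc|^2\big)\dd x.
\]
Thus $\int_0^1|\Delta G|^2\dd\alpha\ll(XK)^\eps(1+P)W$, and the lemma follows.
\end{proof}

Now let $f$ be as in Proposition \ref{P:mobius}, and put $A=Xy\ge1$.

\medskip
\textbf{Smoothing}. Extend $f$ to $\R^2$ by setting $f(x,\eta)=f(n,\eta)$ for $n-\frac12\le x<n+\frac12$. From \eqref{eq:hyp} and $|f|\le1$ we obtain
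\begin{equation}\label{eq:modulus}
\|f(\cdot+u,\cdot+z)-f\|_2^2\ll y|u|+X|z|,\qquad\|f\|_2^2\ll X\min(1,y).
\end{equation}
The second estimate uses $\int|f(n,\eta)|\dd\eta\ll y$, which follows from \eqref{eq:hyp} by telescoping.

Fix a smooth probability density $\omega$ supported in $[-\frac14,\frac14]^2$, and set
\[
\omega_T(u,z):=\frac{T^2}A\,\omega\Big(\frac{Tu}X,\frac{Tz}y\Big).
\]
Put $T_0=\max(1,y)$. Let $T$ run through $T_0,2T_0,4T_0,\dots,T_1$, where $T_1$ is the first term that is at least $X^2$. Define $f_{T_0}=f*\omega_{T_0}$, and $f_T=f*(\omega_T-\omega_{T/2})$ for $T>T_0$. All these functions are supported in $[X/2,3X]\times[-1,1]$. By \eqref{eq:modulus},
\begin{equation}\label{eq:pieces}
\|\partial_x^i\partial_\eta^jf_T\|_2\ll b_{i,j}:=\Big(\frac AT\Big)^{1/2}\Big(\frac TX\Big)^i\Big(\frac Ty\Big)^j\qquad(0\le i,j\le2).
\end{equation}
Indeed, for $T=T_0$ we have $\|f\|_2^2\ll A/T_0$. For $T>T_0$ the kernel and its derivatives have integral zero, so the first estimate in \eqref{eq:modulus} applies.

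The pieces sum to $f*\omega_{T_1}$. The support of $\omega_{T_1}$ lies in $|u|<1/2$, so at integer $x$ this convolution acts only on $\eta$. By \eqref{eq:inversion} and \eqref{eq:hyp},
\[
\int_0^1|\Delta^*(f-f*\omega_{T_1})|\dd\alpha\ll Xy/T_1\le1.
\]
By \eqref{eq:inversion} again, $\Delta^*(f*\omega_{T_1})$ is a sum of $O((\log X)^2)$ terms $\Delta G$, where
\[
G(x,\eta)=\sum_{D\le d<2D}\mu(d)f_T(dx,d\eta)
\]
and $D\le3X$ is a power of two. It suffices to treat one such $G$.

\medskip
\textbf{Cancellation in $d$}. Let $F=\partial_x^i\partial_\eta^jf_T$ with $i,j\in\{0,1\}$. Then
\[
\partial_x^i\partial_\eta^jG=\sum_{D\le d<2D}\mu(d)d^{i+j-1}U_dF,\qquad U_dF(x,\eta):=d\cdot F(dx,d\eta).
\]
The map sending $F$ to $e^sF(e^s\cos\theta,e^s\sin\theta)$ is an isometry onto $L^2(\mathrm ds\,\mathrm d\theta)$. It turns $U_d$ into translation by $\log d$ in $s$, and it turns $1+x\partial_x+\eta\partial_\eta$ into $\partial_s$. Plancherel's theorem in $s$ therefore gives
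\[
\|\partial_x^i\partial_\eta^jG\|_2^2=\int_\R\Big|\sum_{D\le d<2D}\mu(d)d^{i+j-1}e^{\sqrt{-1}\,t\log d}\Big|^2\dd\lambda(t)
\]
for a positive measure $\lambda$ satisfying
\[
\int\mathrm d\lambda=\|F\|_2^2\ll b_{i,j}^2,\qquad\int t^2\dd\lambda=\|F+x\partial_xF+\eta\partial_\eta F\|_2^2\ll X^6b_{i,j}^2.
\]
The last step uses \eqref{eq:pieces} and $T+T/y\ll X^3$.

By \eqref{eq:zeta} and partial summation, the sum over $d$ is $O(D^{i+j-1+\Theta+\eps}(1+|t|)^\eps)$. Moreover $(1+|t|)^{2\eps}\ll X^{6\eps}(1+t^2/X^6)$ for $\eps\le1$. Hence $G$ satisfies the hypotheses of Lemma \ref{L:smooth} with
\[
B\ll X^{4\eps}D^{\Theta-1}(A/T)^{1/2},\qquad P=DT/X,\qquad K=DT/y,
\]
and $1\le K\ll X^4$.

\medskip
\textbf{Conclusion}. Lemma \ref{L:smooth} now gives
\[
\int_0^1|\Delta G|\dd\alpha\ll X^{9\eps}\Big(\min\big(D^\Theta T^{1/2},\ D^{\Theta-1}(A/T)^{1/2}\big)+D^{\Theta-1/2}y^{1/2}\Big).
\]
The minimum is at most the geometric mean with weights $1-\Theta$ and $\Theta$. That mean is $A^{\Theta/2}T^{1/2-\Theta}\le A^{\Theta/2}$. The last term is
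\[
\ll X^{\Theta-1/2}y^{1/2}=A^{\Theta/2}(y/X)^{(1-\Theta)/2}\le A^{\Theta/2}.
\]
Summing over $T$ and $D$ and rescaling $\eps$ proves the proposition. \qed

\section{The quantitative applications}\label{S:app}

\begin{proof}[Proof of Theorem \ref{T:fourth}(1)]
We may assume $\psi(1)>0$. Let $M_j(\alpha)$ be the maximum in Proposition \ref{P:block} for $X=2^j$ and $y=\psi(2^j)$. Monotonicity gives $A\le\Phi(2^j)$, so the series
\[
\sum_{j\ge1}\frac{M_j(\alpha)}{j^{k+l+3}\,\Phi(2^j)^{1/4}}
\]
has finite integral. It therefore converges for almost every $\alpha$. For such $\alpha$, and $2^J<N\le2^{J+1}$ with $J\ge1$,
\[
|R(N,\alpha)-\Phi(N)|\le O(1)+\sum_{1\le j\le J}M_j(\alpha)\ll J^{k+l+3}\,\Phi(N)^{1/4}.\qedhere
\]
\end{proof}

To prove \eqref{eq:mainae} we need an estimate for constant $\psi$ that is uniform in the constant. Write $E_\eta(N,\alpha)$ for the error $E(N,\alpha)$ belonging to $\psi\equiv\eta$.

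\begin{Lemma}[Constant approximation functions]\label{L:rect}
For almost every $\alpha$ we have, uniformly in $N\in\N$ and $0\le\eta\le1/2$,
\[
E_\eta(N,\alpha)\ll N^\eps(1+N\eta)^{\frac1{4-2\Theta}}.
\]
\end{Lemma}
\begin{proof}
Almost every $\alpha$ satisfies $m\|m\alpha\|\gg m^{-\eps}$ for every $\eps>0$. For such $\alpha$, the number of $m\le M$ with $m\alpha$ in any given arc of $\R/\Z$ differs from its expected value by $O(M^\eps)$; see \cite[Chapter 2, Theorem 3.2]{KN}.

Put $A=1+N\eta$. We have $E_\eta(N,\alpha)=\sum_{d\le N}\mu(d)g(d)$, where
\[
g(d):=\#\{1\le m\le N/d:\|m\alpha\|\le\eta/d\}-\frac{2\eta}d\Big\lfloor\frac Nd\Big\rfloor\ll N^\eps.
\]
Both terms defining $g$ are non-increasing in $d$, and the second is at most $2A/d^2$. The restriction of $g$ to $[D,2D)$ therefore has variation $O(N^\eps+A/D^2)$. We apply Lemma \ref{L:mob} to each dyadic range with $D\le N$.

If $D\le A^{1/2}$, then that lemma and the trivial bound show that the range contributes
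\[
\ll N^{2\eps}\min(D,\ D^{\Theta-1}A^{1/2})\le N^{2\eps}A^{\frac1{4-2\Theta}}.
\]
If $A^{1/2}<D\le CN^\eps A^{1/2}$, with $C=C(\alpha,\eps)$ large, it contributes $O(N^{3\eps}A^{\Theta/2})$. For larger $D$ the first term in $g(d)$ vanishes, since any $m$ counted there has $m\|m\alpha\|\le A/D^2$. The variation is then $O(A/D^2)$, and the range contributes $O(N^\eps AD^{\Theta-2})=O(N^\eps A^{\Theta/2})$. Since $\Theta/2\le1/(4-2\Theta)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The terms $n\le2$ contribute $O(1)$. Let $X\ge2$ be a power of two.

For \eqref{eq:mainL1}, put $f(n,\eta)=\one_{[X<n\le\min(2X,N)]}\one_{[|\eta|\le\psi(n)]}$. The restriction of $\psi$ to this range of $n$ has variation at most $3V(N)/X$, and trivially also $O(X)$. So \eqref{eq:hyp} holds with $y=\min(X,V(N)/X)$. Apply Proposition \ref{P:mobius} and sum over $X<N$.

For \eqref{eq:mainae}, define for each partition $\II_j$ of $(X,2X]$ the vector-valued function
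\[
f^{(j)}(n,\eta):=\Big(\one_{[n\in I]}\big(\one_{[|\eta|\le\psi(n)]}-\one_{[|\eta|\le\psi(n_I)]}\big)\Big)_{I\in\II_j}.
\]
At most one component is non-zero at any point. The component $I$ contributes at most $4\sum_{n,n+1\in I}|\psi(n+1)-\psi(n)|$ to the first sum in \eqref{eq:hyp}. Hence \eqref{eq:hyp} holds with $y=\min(X,V(2X)/X)$, uniformly in $j$. By Proposition \ref{P:mobius}, Markov's inequality and the Borel--Cantelli lemma, almost every $\alpha$ satisfies
\[
\sum_j|\Delta^*f^{(j)}(\alpha)|\ll X^{2\eps}V(2X)^{\Theta/2}
\]
for all powers of two $X$.

Let $X<N\le2X$, and decompose $(X,N]$ into blocks, at most one from each $\II_j$. A block $I=(u,v]\in\II_j$ contributes to $E(N,\alpha)-E(X,\alpha)$ one component of $\Delta^*f^{(j)}(\alpha)$, plus
\[
E_{\psi(n_I)}(v,\alpha)-E_{\psi(n_I)}(u,\alpha).
\]
As $2X\psi(n_I)\le2V(2X)$, Lemma \ref{L:rect} bounds this difference by $O(X^\eps V(2X)^{1/(4-2\Theta)})$. Summing over the blocks, and then over the dyadic ranges, proves \eqref{eq:mainae}.
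\end{proof}

\begin{proof}[Proof of Theorem \ref{T:reduced}(3)]
Let $X$ be a large power of two. Put $y=\psi(X)$ and $A=\Psi(X)$, so that $Xy\ll A$. The prime number theorem gives $\sum_{d\le x}\mu(d)\ll x\exp(-c_0\sqrt{\log x})$ with an absolute $c_0>0$. Choose a power of two
\[
D_0\asymp A^{1/2}\exp\big(-\tfrac14c_0\sqrt{\log A}\big).
\]
For $X<N\le2X$ we expand $E(N,\alpha)-E(X,\alpha)$ by \eqref{eq:inversion}.

For $d<D_0$, apply Proposition \ref{P:block} to $m\mapsto\psi(dm)/d$ on $(X/d,2X/d]$. These $d$ contribute $O(A^{1/4}D_0^{1/2}(\log X)^3)$ to the integral of the maximum over $N$.

A range $D\le d<2D$ with $D\ge D_0$ contributes $\Delta G$, where
\[
G(m,\eta)=\sum_{D\le d<2D}\mu(d)\one_{[X<dm\le N,\ d|\eta|\le\psi(dm)]}.
\]
Since $\psi$ is non-increasing, the conditions confine $d$ to an interval. Thus, uniformly in $N$,
\[
|G(m,\eta)|\ll D\exp(-c_0\sqrt{\log D})\,\one_{[1\le m\le2X/D,\ |\eta|\le y/D]},
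\]
and so $\int_0^1\max_N|\Delta G|\dd\alpha\ll(A/D)\exp(-c_0\sqrt{\log D})$. As $\log D_0\ge\frac14\log A$, we obtain in total
\[
\int_0^1\max_{X<N\le2X}|E(N,\alpha)-E(X,\alpha)|\dd\alpha\ll A^{1/2}\exp\big(-\tfrac18c_0\sqrt{\log A}\big)(\log X)^3.
\]
We sum over $X$ as in the proof of Theorem \ref{T:fourth}(1). The powers of $\log N$ are absorbed because $\Psi(N)\ge N^\delta$.
\end{proof}

\section{The lower bounds}\label{S:lower}

\subsection*{Reduced fractions}
We now prove the lower bound in Theorem \ref{T:reduced}(1). The idea is to average $E$ over points slightly to the right of fractions with prime denominator. This isolates the following sum. For a smooth $g$ supported in $[\frac12,3]$, put
\[
Z_g(Y):=\frac1Y\sum_{j\ge1}\frac{\varphi(j)}j\,g\Big(\frac jY\Big)-\frac6{\pi^2}\int g.
\]

\begin{Lemma}\label{L:Z}
Let $0<\eps<1/100$. Then $Z_g(Y)\ll\|g\|_{C^4}Y^{\Theta-2+\eps}$ for $Y\ge1$. Moreover, there is a smooth probability density $g$ supported in $[1,2]$ such that $|Z_g(Y)|\ge Y^{\Theta-2-\eps}$ for arbitrarily large $Y$.
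\end{Lemma}
\begin{proof}
Write $\widetilde g(s)=\int g(t)t^{s-1}\dd t$. For $\Re s>1$,
\begin{equation}\label{eq:mellin}
\int_0^\infty\sum_{j\ge1}\frac{\varphi(j)}jg\Big(\frac jY\Big)\frac{\mathrm dY}{Y^{s+1}}=\widetilde g(s)\frac{\zeta(s)}{\zeta(s+1)}.
\end{equation}
Invert this transform and move the contour to $\Re s=\Theta-1+\eps$, crossing only the pole at $s=1$. The upper bound follows from \eqref{eq:zeta}, together with $\zeta(s)\ll|s|^{1+\eps}$ and $\widetilde g(s)\ll\|g\|_{C^4}|s|^{-4}$ for $|\Im s|\ge1$.

Next choose a non-trivial zero $\rho$ with $\Re\rho>\Theta-\eps$. Choose $g$ with support so narrow that $\widetilde g(\rho-1)\ne0$. Since $-1<\Re(\rho-1)<0$, we have $\zeta(\rho-1)\ne0$, so the right-hand side of \eqref{eq:mellin} has a pole at $\rho-1$. The sum on the left vanishes for $Y<1/2$. If $Z_g(Y)\ll Y^{\Theta-2-\eps}$, the left-hand side would therefore continue to $\Re s>\Theta-1-\eps$ with no pole other than $s=1$. This is a contradiction.
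\end{proof}

Fix $\eps$ and $g$ as in the lemma, and let $Y$ be large with $|Z_g(Y)|\ge Y^{\Theta-2-\eps}$. Put $\theta=Y^{-3\eps}$.

\medskip
\textbf{Choice of scale}. The growth of $\Psi$ forces $n\psi(n)$ to be unbounded. Let $X$ be the least integer with $X\psi(X)\ge\theta Y^2$, so that $X\ge2\theta Y^2$. The sequence $n\psi(n)$ increases by at most $1/2$ at each step, and hence $n\psi(n)\le2\theta Y^2$ for all $n\le X$. It follows that $X^\delta\le\Psi(X)\ll\theta Y^2\log X$. Consequently
\[
\log X\ll\log Y,\qquad\Psi(X)\ll Y^2.
\]
Put $X'=\lfloor(1-\theta)X\rfloor$ and $I=(X',X]\cap\Z$. For $n\in I$ we have $\psi(n)\asymp\theta Y^2/X$, and so
\[
M:=\sum_{n\in I}2\psi(n)\asymp\theta^2Y^2.
\]

\medskip
\textbf{The test measure}. Put $Q=X/Y\ge2\theta Y$. Let $\nu$ be the law, modulo $1$, of
\[
\alpha=\frac pq+\frac{Yu}{qX}.
\]
Here $q$ is a uniformly chosen prime in $(Q,2Q]$, $p$ is uniform in $\{1,\dots,q-1\}$, and $u$ has density $g$. Each fraction $p/q$ has probability $O(Q^{-2}\log Q)$. Given $p/q$, the point $\alpha$ lies within $2Q^{-2}$ of it and has density $O(Q^2)$. The fractions are $(2Q)^{-2}$-separated, so $\nu$ has density $O(\log Y)$.

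\medskip
\textbf{The average number of solutions}. Fix $q$ and write $j=aq-np$. The inequality \eqref{eq:basic} becomes $|nYu/X-j|\le q\psi(n)$. Its probability with respect to $u$ is
\begin{equation}\label{eq:w}
w(n,j)=\frac1Y\int_{|z|\le q\psi(n)}g_{n,z}\Big(\frac jY\Big)\dd z,\qquad g_{n,z}(t):=\frac Xn\,g\Big(\frac Xn\Big(t+\frac zY\Big)\Big).
\end{equation}
For $n\in I$ we have $X/n=1+O(\theta)$ and $q\psi(n)\ll\theta Y$. Thus $g_{n,z}$ is a probability density supported in $[\frac12,3]$, and $\|g_{n,z}-g\|_{C^4}\ll\theta$. In particular only $Y/2\le j\le3Y$ matters. Also, $w(n,j)$ is the integral of $g$ between the limits $(j\pm q\psi(n))X/(nY)$. Each limit is a sum of two bounded monotone sequences, so $w(n,j)$ has variation $O(1)$ in $n\in I$.

We now average over $p$, for fixed $j$. Suppose first that $q\nmid j$. Then $q\nmid n$, and for each such $n$ exactly one $p$ makes $a=(np+j)/q$ an integer. In that case $\gcd(a,n)=\gcd(j,n)$. By inclusion--exclusion, $j$ contributes
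\[
\frac1{q-1}\sum_{\substack{n\in I\\ \gcd(n,qj)=1}}w(n,j)=\frac{\varphi(j)}{qj}\sum_{n\in I}w(n,j)+O\Big(\frac{\tau(j)}q\Big).
\]
Suppose instead that $j=qj'$. Then $n=qn'$ and $a=n'p+j'$. Coprimality means that $\gcd(n',j')=1$ and $q\nmid n'p+j'$. For each $p$, these conditions exclude exactly one class of $n'$ modulo every prime dividing $j$. We obtain the same main term, with error $O(\tau(j))$. There are at most $3Y/q$ such $j$.

The errors total $O(Y^{1+\eps}/q)=O(Y^{4\eps})$. By \eqref{eq:w} and Lemma \ref{L:Z}, the main terms total
\[
\frac1q\sum_{n\in I}\int_{|z|\le q\psi(n)}\Big(\frac6{\pi^2}+Z_{g_{n,z}}(Y)\Big)\dd z=M\Big(\frac6{\pi^2}+Z_g(Y)+O(Y^{\Theta-2-2\eps})\Big),
\]
uniformly in $q$. On the other hand, $\sum_{n\le x}\varphi(n)/n=6x/\pi^2+O(\log x)$ gives $\Psi(X)-\Psi(X')=6M/\pi^2+O(\log Y)$. Subtracting, we find that
\[
\Big|\int\big(E(X,\alpha)-E(X',\alpha)\big)\dd\nu(\alpha)\Big|\gg MY^{\Theta-2-\eps}\gg Y^{\Theta-7\eps}.
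\]
Since $\nu$ has density $O(\log Y)$, one of $N=X$ and $N=X'$ satisfies
\[
\int_0^1|E(N,\alpha)|\dd\alpha\gg Y^{\Theta-8\eps}\gg\Psi(N)^{\Theta/2-4\eps}.
\]
Letting $Y\to\infty$ and then $\eps\to0$ completes the proof of Theorem \ref{T:reduced}. \qed

\subsection*{Optimality in every dimension}
We prove Theorem \ref{T:fourth}(2) by choosing $\psi$ at random. Let $C$ be a large constant. For each large power of two $X$, split $(X,2X]$ into $J\asymp X^{\sigma/2}$ intervals $I=(u,v]$ with integer endpoints and lengths between $CX^{1-\sigma/2}$ and $3CX^{1-\sigma/2}$. Let $m_I\asymp|I|X^{l-1}$ be the number of $n\in\Z^l$ with $|n|\in I$. On $I$, let $\psi$ be the constant determined by
\[
(2\psi)^k=v^{\sigma-l}+\frac{\xi_I}{2m_I},
\]
where the $\xi_I$ are independent and uniform in $\{0,1\}$. For the finitely many remaining $m\in\N$, set $(2\psi(m))^k=m^{\sigma-l}$.

We have $m_I(u^{\sigma-l}-v^{\sigma-l})\gg|I|^2X^{\sigma-2}\ge C^2$. For large $C$, the value $(2\psi)^k$ on $I$ therefore lies in $[v^{\sigma-l},u^{\sigma-l}]$. So $\psi$ is non-increasing and $\Phi(N)\asymp N^\sigma$.

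Fix any $\alpha$. Changing $\xi_I$ changes the main term over $I$ by exactly $1/2$, and changes the number of solutions by an integer. The increment of $R-\Phi$ over $(X,2X]$ thus has the form $x_0+\sum_I\xi_Ix_I$ with $|x_I|\ge1/2$. By Erd\H{o}s's form of the Littlewood--Offord lemma \cite{E45}, such a sum lies in a given open interval of length $1/2$ with probability $O(J^{-1/2})$. For a small constant $c>0$, its absolute value therefore exceeds $cX^{\sigma/4}$ with probability at least $1/2$.

These events are independent for different $X$, so almost surely infinitely many occur. By Fubini's theorem, almost every $\psi$ constructed in this way satisfies \eqref{eq:omega}. \qed

\subsection*{Power functions}
Finally we prove Theorem \ref{T:fourth}(3), with $\psi(x)=\frac12x^{-s}$. Here the discrepancy of a finite sequence in $\R/\Z$ means the largest difference between the actual and expected numbers of points in an arc.

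For almost every $\alpha$ there are infinitely many reduced fractions with
\begin{equation}\label{eq:conv}
\tfrac13q^{-2}\le|\alpha-p/q|\le q^{-2},
\end{equation}
namely the convergents followed by a partial quotient $1$. We first show that the auxiliary number $\alpha'=2\alpha-p/q$ is well distributed. Let $Q$ be the power of two with $Q<q\le2Q$. By the Erd\H{o}s--Tur\'an inequality, any run of at most $Q^2$ consecutive multiples of $\alpha'$ has discrepancy $O(1+U_Q(\alpha'))$, where
\[
U_Q(x):=\sum_{1\le h\le Q^2}\frac1h\min(Q^2,\|hx\|^{-1}),\qquad\int_0^1U_Q\dd x\ll(\log Q)^2.
\]
The intervals of radius $2q^{-2}$ about the reduced fractions $p/q$ with $Q<q\le2Q$ have bounded overlap. Hence the set of $\alpha$ for which some such fraction satisfies both \eqref{eq:conv} and $U_Q(\alpha')>(\log Q)^4$ has measure $O((\log Q)^{-2})$. By the Borel--Cantelli lemma, for almost every $\alpha$ all these discrepancies are $O((\log q)^4)$.

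Take such an $\alpha$, and a fraction \eqref{eq:conv} with $q$ large. After replacing $(\alpha,p)$ by $(-\alpha,-p)$ if necessary, we have $\beta:=\alpha-p/q>0$. Define $X$ by $\psi'(X)=-\beta$, so that $X^{1+s}\asymp q^2$, and put $Z=X^{(1-s)/4}$. The function $t(x)=q(\beta x+\psi(x))$ satisfies $t'(X)=0$ and $t''\asymp(qZ)^{-2}$ on $[X,2X]$. Note also that $qZ\asymp X/Z$.

Fix a small $\kappa>0$, and choose an integer $m$ with $1\le m+\frac14-t(X)\le2$. There is then a set $I\subset[X,2X]$ of consecutive integers such that $q$ divides $|I|$, $|I|\asymp\kappa qZ$, and
\[
m+\tfrac14\le t(n)\le m+\tfrac14+\kappa\qquad(n\in I).
\]
Outside a null set of $\alpha$, the number of solutions with $n\in I$ minus its expectation is
\[
\sum_{n\in I}\{n\alpha-\psi(n)\}-\sum_{n\in I}\{n\alpha+\psi(n)\}.
\]
We have $n\alpha+\psi(n)=(np+t(n))/q$, and $np+m$ runs through complete residue systems modulo $q$. The second sum is therefore
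\[
\frac{|I|}2-\Big(\frac14+O(\kappa)\Big)\frac{|I|}q.
\]
On the other hand, $n\alpha-\psi(n)=n\alpha'-(m+\frac14)/q+O(\kappa/q)$, and $|I|\le Q^2$. These points have discrepancy $O(\kappa|I|/q+(\log q)^4)$. By Koksma's inequality, the first sum is $|I|/2$ up to an error of that size. For small $\kappa$ and large $q$, the difference of the two sums is $\gg\kappa Z\asymp\kappa\,\Phi(2X)^{1/4}$. This proves \eqref{eq:omega}. \qed

\end{document}
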